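\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\title[Unique Continuation on Metric Surfaces]{Unique Continuation for Quasi-Minimizers on Metric Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{stand}[thm]{Standing Hypotheses}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\e}{\epsilon}
\newcommand{\ol}{\overline}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\div}{\operatorname{div}}
\def\Xint#1{\mathchoice
{\XXint\displaystyle\textstyle{#1}}%
{\XXint\textstyle\scriptstyle{#1}}%
{\XXint\scriptstyle\scriptscriptstyle{#1}}%
{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}%
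\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}
\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
\def\dashint{\Xint-}

\begin{document}

\begin{abstract}
We prove the strong unique continuation property, a three circles theorem and a doubling inequality for quasi-minimizers of $p$-energy functionals in two dimensions. The underlying space is the plane or, more generally, a doubling space with a Poincar\'e inequality that is locally quasisymmetric to the plane. The results cover equations of $p$-Laplacian type with measurable coefficients, eigenfunctions of the $p$-Laplacian, and $\infty$-harmonic functions. The proof combines De Giorgi's method with Euler's formula for planar graphs.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the zero sets of solutions to variational problems in two dimensions. In the plane the model functional is
\begin{equation}\label{eq_model}
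\int \big(a|\nabla u|^p+V|u|^p\big)\,dx,
\end{equation}
where $1<p<\infty$ and the coefficient $a$ is merely measurable and lies between two positive constants. Its critical points solve
\begin{equation}\label{eq_EL}
\div\big(a|\nabla u|^{p-2}\nabla u\big)\;=\;V|u|^{p-2}u .
\end{equation}
We prove that a solution in a domain vanishes identically if it vanishes to infinite order at one point, or on a set of positive measure. No equation is needed for this. The same is true for the quasi-minimizers of Giaquinta and Giusti \cite{GG}, whose energy is minimal only up to a constant factor.

The results are quantitative. Write $S(z,r)$ for the maximum of $|u|$ on the closed disc of center $z$ and radius $r$. Theorem \ref{thm_three} is the three circles inequality
$$
S(z_0,2R)\;\le\; C\,S(z_0,R)^{\vartheta}\,S(z_0,4R)^{1-\vartheta}.
$$
Theorem \ref{thm_doubling} states that growth at one scale controls growth at all smaller scales:
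$$
S(z,2r)\;\le\; e^{C(N+1)}S(z,r),\qquad\text{where } N=\log\frac{S(z_0,4R)}{S(z_0,R)},
$$
for $|z-z_0|<R$ and $r\le R$. It also bounds by $C(N+1)$ the number of nodal domains that meet the disc of radius $R$. The linear dependence on $N$ is optimal even for harmonic polynomials. If $V\neq0$, the radius $R$ has to be small.

Quasi-minimizers make sense on a metric measure space once $|\nabla u|$ is replaced by an upper gradient. On doubling spaces with a Poincar\'e inequality, H\"older continuity and Harnack's inequality were obtained by Kinnunen and Shanmugalingam \cite{KS}. Gong, Manfredi and Parviainen \cite{GMP} extended both to functionals with lower order terms. We work in their setting, and our main result (Theorem \ref{thm_main}) applies whenever the space is locally quasisymmetric to the plane. This includes the plane with any $p$-admissible weight. Some topological assumption is necessary, even in dimension two (Remark \ref{rmk_sharp}).

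Our approach has an analytic half and a combinatorial half. De Giorgi's method, applied to one component of a level set at a time, shows that $u$ grows by a fixed factor wherever that component is narrow (Theorem \ref{thm_growth}). Nothing else about $u$ is used afterwards. If $u$ decays by a factor $e^{-T}$ across an annulus, we draw a planar graph, and Euler's formula shows that some set $\{|u|>h\}$ has at least $cT$ components. Most of these are narrow, so $u$ must grow at a comparable rate on all larger annuli.

For linear equations in the plane, unique continuation with measurable coefficients follows from the theory of quasiregular mappings; see Alessandrini and Magnanini \cite{AM} and Alessandrini \cite{Al}. It fails in higher dimensions, by examples of Miller \cite{Mi} and Martio \cite{Ma}. For planar $p$-harmonic functions it holds because the complex gradient is quasiregular, as shown by Bojarski and Iwaniec \cite{BI} and Manfredi \cite{Man}. Alessandrini and Sigalotti \cite{AS} and Guo and Kar \cite{GK} treated Lipschitz coefficients. Granlund and Marola \cite{GM} considered more general equations, under the assumption that the boundary values have finitely many relative extrema.

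As far as we know, in the plane it was undecided whether a nonzero solution can vanish on an open set in each of the following cases: equation \eqref{eq_EL} with $p\ne2$ and measurable $a$, eigenfunctions of the $p$-Laplacian with $p\neq2$, and quasi-minimizers for any $p$. The second case is the hypothesis under which Dr\'abek and Robinson \cite{DR} proved Courant's nodal domain theorem for the $p$-Laplacian, so that theorem now holds unconditionally in the plane (Corollary \ref{cor_eigen}). Our methods also apply to $\infty$-harmonic functions.

Several ingredients have a long history. That many disjoint tracts force fast growth is the principle behind the Denjoy--Carleman--Ahlfors theorem, and its derivation from a growth lemma goes back to Landis \cite{La}. The link between growth and sign changes of planar harmonic functions was exploited by Nadirashvili \cite{Na} and by Nazarov, Polterovich and Sodin \cite{NPS}. Bou-Rabee, Cooperman and Ganguly \cite{BCG} used planarity and the maximum principle to prove a unique continuation theorem for harmonic functions on periodic planar graphs. The new steps here are Lemma \ref{lemma_many}, which produces tracts from decay without any equation or conjugate function, and Lemma \ref{lemma_gap}, which leads to the doubling inequality.

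Section \ref{sect_prelim} collects background on metric spaces. Section \ref{sect_qmin} contains the Caccioppoli inequality for components, and Section \ref{sect_growth} the growth property. In Section \ref{sect_tracts} we count tracts. The three circles and doubling inequalities are proved in Section \ref{sect_doubling}, and unique continuation in Section \ref{sect_uc}.

\section{Preliminaries}\label{sect_prelim}

\subsection{Notation}
Balls in a metric space are denoted by $B(x,r)$ and open Euclidean discs by $\Delta(z,r)$. We write $tB$ and $t\Delta$ for their concentric dilates. The mean value of $\psi$ over a set $E$ is $\psi_E$, and $\psi_+=\max\{\psi,0\}$. For a continuous function $u$ on a planar open set,
$$
S(z,r)\;=\;\max_{\ol\Delta(z,r)}|u| .
$$
A \emph{nodal domain} of $u$ is a component of $\{u\ne0\}$.

\subsection{Newtonian spaces and Poincar\'e inequalities}
Let $(X,d,\mu)$ be a metric measure space. A Borel function $g\ge0$ is an \emph{upper gradient} of $u$ if $|u(x)-u(y)|\le\int_\gamma g\,ds$ for every rectifiable curve $\gamma$ from $x$ to $y$. The Newtonian space $N^{1,p}$ consists of the $L^p$ functions with an upper gradient in $L^p$, and $g_u$ denotes the minimal $p$-weak upper gradient. We use the usual calculus for $g_u$, including the Leibniz rule and the fact that $g_u=g_v$ a.e.\ on $\{u=v\}$. Our reference is \cite{BB}.

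\begin{stand}\label{standhyp}
The space $X$ is complete, $\mu$ is doubling, and $X$ supports a weak $(1,p)$-Poincar\'e inequality, where $1<p<\infty$. We fix an exponent $Q>p$ such that
\begin{equation}\label{eq_lower}
\mu(B(x,r))\;\ge\; c\,(r/r_0)^Q\,\mu(B(x_0,r_0))\qquad\text{for } x\in B(x_0,r_0),\ 0<r\le r_0 .
\end{equation}
\end{stand}

For the unweighted plane any $Q\ge2$ with $Q>p$ will do. We need three known consequences of these hypotheses. First, $X$ is quasiconvex: any two points $x,y$ are joined by a curve of length at most $C_0\,d(x,y)$. Second, with $p^*=Qp/(Q-p)$,
\begin{equation}\label{eq_sobolev}
\Big(\dashint_B|\psi|^{p^*}d\mu\Big)^{1/p^*}\;\le\; C R\Big(\dashint_B g_\psi^p\,d\mu\Big)^{1/p}
\end{equation}
for all balls $B$ of radius $R<\frac13\diam X$ and all $\psi\in N^{1,p}_0(B)$. For both facts see \cite[Chapters 4 and 5]{BB}. Third, by the theorem of Keith and Zhong \cite{KZ}, there are $q\in(1,p)$ and $\tau\ge1$ such that for all balls $B$ of radius $R$,
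\begin{equation}\label{eq_PI}
\dashint_B|\psi-\psi_B|\,d\mu\;\le\; CR\Big(\dashint_{\tau B}g_\psi^q\,d\mu\Big)^{1/q}.
\end{equation}

\subsection{Planar charts}

\begin{defn}
A \emph{planar chart} is an open set $U\subset X$ that is the image of a domain in $\R^2$ under a quasisymmetric homeomorphism. We identify $U$ with that domain. Thus there is a homeomorphism $\eta$ of $[0,\infty)$ such that, for $x,y,z\in U$,
$$
|z-x|\le t|z-y|\quad\text{implies}\quad d(z,x)\le\eta(t)\,d(z,y).
$$
For a disc $\Delta\Subset U$ we put $\ell(\Delta)=2\diam_d\Delta$.
\end{defn}

\begin{eg}
If $\omega$ is a $p$-admissible weight on $\R^2$, then $(\R^2,|\cdot|,\omega\,dx)$ satisfies Standing Hypotheses \ref{standhyp} and is itself a planar chart. Here $g_u=|\nabla u|$; see \cite[Appendix A]{BB}. An Ahlfors $2$-regular, linearly locally contractible metric $2$-sphere satisfies the hypotheses by Semmes \cite{Se}, and is covered by planar charts by Bonk and Kleiner \cite{BK}.
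\end{eg}

In a chart, discs can be used in place of balls.

\begin{lemma}\label{lemma_chart}
Let $\Delta=\Delta(z,r)$ and $\ell=\ell(\Delta)$. The following statements hold provided that the discs named in them are compactly contained in the chart $U$. The constants depend only on $\eta$, on Standing Hypotheses \ref{standhyp}, and on the indicated parameters.
\begin{enumerate}
\item $B(z,\ell/C)\subset\Delta\subset B(z,\ell)$. For each $t\ge1$ there is $\lambda=\lambda(t)$ with $B(z,t\ell)\subset\lambda\Delta$.
\item If a disc $\Delta'\supset\Delta$ has radius at most $\lambda r$, then $\ell(\Delta')\le C(\lambda)\ell$ and $\mu(\Delta')\le C(\lambda)\mu(\Delta)$.
\item For each $\e>0$ there is $\lambda=\lambda(\e)$ with $\mu(\Delta)\le\e\mu(\lambda\Delta)$.
\item There is $\lambda_0\ge2$ such that, for all $\psi\in N^{1,p}_{\rm loc}(\lambda_0\Delta)$,
$$
\dashint_\Delta|\psi-\psi_\Delta|\,d\mu\;\le\; C\ell\Big(\dashint_{\lambda_0\Delta}g_\psi^q\,d\mu\Big)^{1/q}.
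$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda\ge1$. For $x\in\Delta$ and $y\in\partial(\lambda\Delta)$ we have $d(z,x)\le\eta(1/\lambda)d(z,y)$, so $d(z,y)\ge\ell/(4\eta(1/\lambda))$. A curve from $z$ that leaves $\lambda\Delta$ meets $\partial(\lambda\Delta)$. By quasiconvexity, $\lambda\Delta$ therefore contains the ball about $z$ of radius $\ell/(4C_0\eta(1/\lambda))$. This gives (1).

In (2), quasisymmetry gives $\Delta'\subset B(z,\eta(2\lambda)\ell)$, and the claim follows from (1) and doubling. By (2), each annulus $2^{j+1}\Delta\setminus2^j\Delta$ contains a disc of measure at least $c\mu(2^{j+1}\Delta)\ge c\mu(\Delta)$, which gives (3). For (4), apply \eqref{eq_PI} to $B(z,\ell)$ and use (1) and (2).
\end{proof}

\section{Quasi-minimizers and Caccioppoli Inequalities on Components}\label{sect_qmin}

Fix an open set $\Omega\subset X$, a constant $K\ge1$, and a nonnegative function $f\in L^s_{\rm loc}(\Omega)$ with $Q/p<s<\infty$.

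\begin{defn}\label{defn_qmin}
A continuous function $u\in N^{1,p}_{\rm loc}(\Omega)$ is a \emph{quasi-minimizer with potential $f$} if
\begin{equation}\label{eq_qmin}
\int_{\{\varphi\ne0\}}g_u^p\,d\mu\;\le\;K\int_{\{\varphi\ne0\}}\big(g_{u+\varphi}^p+f|u|^p+f|\varphi|^p\big)\,d\mu
\end{equation}
for all bounded $\varphi\in N^{1,p}(X)$ with compact support in $\Omega$.
\end{defn}

By \emph{the data} we mean $p,Q,s,K$, the constants in Standing Hypotheses \ref{standhyp}, and the function $\eta$ of the chart in use. In Sections \ref{sect_qmin} and \ref{sect_growth} all constants depend only on the data.

\begin{eg}\label{eg_qmin}
(1) Suppose that $u$ is a quasi-minimizer, in the sense of \cite[Definition 3.2]{GMP}, of a functional $\int\mathcal F_0(x,u,g_u)\,d\mu$ with
$$
|\xi|^p-f|t|^p\;\le\;\mathcal F_0(x,t,\xi)\;\le\; L|\xi|^p+f|t|^p .
$$
These are the structure conditions of \cite{GMP} without the source term $f_0$. Then \eqref{eq_qmin} holds with a larger constant, and $u$ has a continuous representative by \cite[Theorem 5.4]{GMP}.

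(2) Let $\omega$ be a $p$-admissible weight on $\R^2$, and let $u$ be a continuous weak solution of $\div\mathcal A(x,u,\nabla u)=\mathcal B(x,u,\nabla u)$, where
\begin{equation}\label{eq_struct}
\begin{gathered}
\mathcal A(x,t,\xi)\cdot\xi\ge\omega|\xi|^p,\qquad |\mathcal A(x,t,\xi)|\le L\omega|\xi|^{p-1},\\
|\mathcal B(x,t,\xi)|\le\omega\big(f^{1/p}|\xi|^{p-1}+f|t|^{p-1}\big).
\end{gathered}
\end{equation}
Testing with $\varphi$ gives
$$
\int_{\{\varphi\ne0\}}\mathcal A\cdot\nabla u\,dx=\int_{\{\varphi\ne0\}}\big(\mathcal A\cdot\nabla(u+\varphi)+\mathcal B\varphi\big)\,dx,
$$
and \eqref{eq_qmin} follows from Young's inequality. For $\omega=1$ the requirement on $f$ is $s>\max\{1,2/p\}$.
\end{eg}

We need the Caccioppoli inequality for a single component of a level set. Let $u$ be a quasi-minimizer, let $w$ be $u$ or $-u$, and let $W\Subset\Omega$ be open. For $c\in\R$ and a component $D$ of $W\cap\{w>c\}$, put
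\begin{equation}\label{eq_v}
v=(w-c)\chi_D,\qquad M=\sup_Wv .
\end{equation}
Since $w=c$ on $W\cap\partial D$, the function $v$ is continuous in $W$. For $k>0$, near any point of $W$ the function $(v-k)_+$ agrees either with $0$ or with $(w-c-k)_+$. Hence it lies in $N^{1,p}_{\rm loc}(W)$.

\begin{lemma}[Caccioppoli inequality]\label{lemma_cacc}
Let $v$ be as in \eqref{eq_v}, and assume $|c|\le5M$. For $k>0$ and concentric balls $B_r\subset B_R\subset W$ with $r<R$,
$$
\int_{B_r}g^p_{(v-k)_+}d\mu\;\le\;\frac{C}{(R-r)^p}\int_{B_R}(v-k)_+^p\,d\mu+CM^p\int_{B_R\cap\{v>k\}}f\,d\mu .
$$
\end{lemma}

\begin{proof}
Write $v_k=(v-k)_+$ and let $r\le t<t'\le R$. Take a Lipschitz function $\xi$ with values in $[0,1]$, equal to $1$ on $B_t$, compactly supported in $B_{t'}$, and with $g_\xi\le2/(t'-t)$. Apply \eqref{eq_qmin} to $w$ with $\varphi=-\xi v_k$. On $\{\varphi\ne0\}$ we have
$$
w+\varphi=c+k+(1-\xi)v_k,\qquad |w|\le6M,\qquad|\varphi|\le M .
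$$
Therefore
$$
\int_{B_t}g_{v_k}^p\,d\mu\le C\int_{B_{t'}\setminus B_t}g_{v_k}^p\,d\mu+\frac{C}{(t'-t)^p}\int_{B_R}v_k^p\,d\mu+CM^p\int_{B_R\cap\{v>k\}}f\,d\mu .
$$
Add $C\int_{B_t}g_{v_k}^p\,d\mu$ to both sides, divide by $C+1$, and apply the standard iteration lemma \cite[Lemma 6.1]{Gi}.
\end{proof}

For a ball $B$ of radius $R$ put
$$
\Phi(B)=R^p\Big(\dashint_Bf^s\,d\mu\Big)^{1/s}.
$$
By \eqref{eq_lower} and $s>Q/p$, this tends to $0$ with $R$, locally uniformly in $\Omega$. The next lemma is the usual De Giorgi iteration; compare \cite[Lemma 5.1]{GMP}.

\begin{lemma}\label{lemma_DG}
There is $\e_0>0$ with the following property. Let $v$ be as in Lemma \ref{lemma_cacc}, let $B\subset W$ be a ball of radius $R<\frac13\diam X$, and let $0<h<M$. If
$$
\mu(B\cap\{v>M-h\})\le\e_0\mu(B)\qquad\text{and}\qquad\Phi(B)\le(h/M)^p,
$$
then $v\le M-h/2$ on $\frac12B$.
\end{lemma}

\begin{proof}
Put $k_n=M-\frac h2(1+2^{-n})$, $B_n=\frac12(1+2^{-n})B$, and
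$$
Y_n=\mu(B_n\cap\{v>k_n\})/\mu(B).
$$
Let $\psi=\xi(v-k_n)_+$, where the cut-off $\xi$ equals $1$ on $B_{n+1}$ and is supported in the ball midway between $B_{n+1}$ and $B_n$. Lemma \ref{lemma_cacc} and H\"older's inequality give
$$
R^p\dashint_Bg_\psi^p\,d\mu\;\le\; C2^{np}h^pY_n+CM^p\Phi(B)Y_n^{1-1/s}\;\le\; C2^{np}h^pY_n^{1-1/s}.
$$
On $B_{n+1}\cap\{v>k_{n+1}\}$ we have $\psi\ge2^{-n-2}h$. So \eqref{eq_sobolev} yields
$$
Y_{n+1}^{1-p/Q}\le C4^{np}Y_n^{1-1/s}.
$$
As $1-1/s>1-p/Q$, we get $Y_n\to0$ if $Y_0$ is small enough. The conclusion follows by continuity.
\end{proof}

\section{Growth Along Components}\label{sect_growth}

We now isolate the one property of quasi-minimizers that is used in the rest of the paper.

\begin{defn}\label{defn_G}
Let $U\subset\R^2$ be open and $\Lambda\ge2$. A continuous function $u:U\to\R$ belongs to the class $\G(U;\Lambda)$ if the following holds for $w=u$ and $w=-u$, for all $c\in\R$, and for all discs with $\Delta(z,\Lambda r)\Subset U$. Suppose that
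$$
w(z)>c,\qquad w(z)-c\ge|c|/2,\qquad w\le c\ \text{ at some point of }\ol\Delta(z,r).
$$
Then $z$ can be joined, by a polygonal path in $\Delta(z,\Lambda r)\cap\{w>c\}$, to a point $z'$ with
$$
w(z')-c\;>\;8\,(w(z)-c).
$$
\end{defn}

The restriction $w(z)-c\ge|c|/2$ leaves room for a potential, in whose presence the maximum principle holds only approximately.

\begin{eg}\label{eg_infty}
Every $\infty$-harmonic function in $U$ belongs to $\G(U;10)$. Indeed, let $w(\zeta)\le c$ with $|\zeta-z|\le r$. Let $D$ be the component of $\Delta(z,10r)\cap\{w>c\}$ containing $z$, and $M=\sup_D(w-c)$. Comparison with cones \cite{CEG} gives $w(y)-c\le M|y-\zeta|/(9r)$ on $D\cap\Delta(\zeta,9r)$. Hence $M\ge9(w(z)-c)$.
\end{eg}

For quasi-minimizers we first need a substitute for De Giorgi's isoperimetric inequality, in which the assumption on the zero set is topological.

\begin{lemma}\label{lemma_loop}
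Let $\Delta=\Delta(z,r)$, with $2\lambda_0\Delta$ compactly contained in a planar chart. Let $\psi\in N^{1,p}_{\rm loc}(2\lambda_0\Delta)$ be continuous, with $0\le\psi\le1$. If no closed curve in $\{\psi>0\}\cap(2\Delta\setminus\frac12\Delta)$ winds around $z$, then
$$
\frac{\mu(\Delta\cap\{\psi=1\})}{\mu(\Delta)}\;\le\; C\ell(\Delta)\Big(\dashint_{2\lambda_0\Delta}g_\psi^q\,d\mu\Big)^{1/q}.
$$
\end{lemma}

\begin{proof}
Denote the left side by $m$, and the right side without the factor $C$ by $I$. We assume $I<\e m$ and construct a forbidden curve when $\e$ is small. Lemma \ref{lemma_chart}, applied to $2\Delta$, gives $m(1-\psi_{2\Delta})\le CI$. Thus the mean value of $1-\psi$ over $2\Delta$ is at most $C\e$.

Let $\rho=r/(4\lambda_0)$. Choose finitely many equally spaced points $z_i$ on $\partial\Delta$, with consecutive ones at distance at most $\rho$. Put $\Delta_i=\Delta(z_i,\rho)$ and $E_i=\Delta_i\cap\{\psi>1/2\}$. Then $\mu(\Delta_i\setminus E_i)\le C\e\mu(\Delta_i)$.

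Let $V$ be any union of components of $\lambda_0\Delta_i\cap\{\psi>0\}$. The function $(\psi-\frac14)_+\chi_V$ lies in $N^{1,p}_{\rm loc}(\lambda_0\Delta_i)$, and its minimal upper gradient is at most $g_\psi$. It exceeds $\frac14$ on $E_i\cap V$ and vanishes off $V$. By Lemma \ref{lemma_chart} and $I<\e$,
\begin{equation}\label{eq_giant}
\min\{\mu(E_i\cap V),\,\mu(\Delta_i\setminus V)\}\;\le\; C\e\mu(\Delta_i).
\end{equation}
Suppose that each component met $E_i$ in measure less than $\frac13\mu(\Delta_i)$. Then some finite union of components would meet $E_i$ in measure between $\frac13\mu(\Delta_i)$ and $\frac23\mu(\Delta_i)$, contradicting \eqref{eq_giant}. So one component $V_i$ has $\mu(E_i\cap V_i)\ge\frac13\mu(\Delta_i)$, and \eqref{eq_giant} gives $\mu(\Delta_i\setminus V_i)\le C\e\mu(\Delta_i)$.

The set $\Delta_{i-1}\cap\Delta_i$ contains a disc of radius $\rho/2$, so for small $\e$ it contains a point $y_i\in V_{i-1}\cap V_i$. Join $y_i$ to $y_{i+1}$ inside $V_i$. The discs $\lambda_0\Delta_i$ are convex and lie in $2\Delta\setminus\frac12\Delta$. Hence the resulting closed curve is homotopic to $\partial\Delta$ in this annulus, which is a contradiction.
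\end{proof}

\begin{thm}\label{thm_growth}
Let $u$ be a quasi-minimizer with potential $f$ in a planar chart $U$. There is $\Lambda\ge2$, depending only on the data, such that every point of $U$ has a neighborhood $U'$ with $u\in\G(U';\Lambda)$. If $f=0$, one may take $U'=U$.
\end{thm}

The proof is in three parts. Part (1) shows that a high level set cannot encircle a low point. This allows us to use Lemma \ref{lemma_loop} in Part (2), where we gain a small factor by the usual telescoping argument. Part (3) iterates the gain.

\begin{proof}
Choose $U'$ so that $\Phi(B)\le\e_1$ for all balls $B\subset U'$, where $\e_1\le2^{-p}$ will depend only on the data. If $f=0$, this is no restriction.

Let $\Delta$ be a disc with center $z$, and put $B=B(z,2\ell(\Delta))$, so that $\Delta\subset\frac12B$. Using Lemma \ref{lemma_chart}, choose in turn a disc $\Delta_1=\lambda_1\Delta$ with $\lambda_1\ge2$, a ball $B'$ centered at $z$, and a constant $\Lambda_0$, such that
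$$
B\subset\Delta_1,\qquad 2\lambda_0\Delta_1\subset\tfrac12B',\qquad\mu(2\Delta_1)\le\e_0\mu(B'),\qquad4B'\subset\Lambda_0\Delta .
$$
Here we assume $\Lambda_0\Delta\Subset U'$. The constant $\Lambda_0$ depends only on the data, and all these sets have comparable diameters and measures. Both balls have radius less than $\frac13\diam X$, because the circle $\partial(\Lambda_0\Delta)$ lies outside $4B'$.

Let $v$ and $M$ be as in \eqref{eq_v} with $W=\Lambda_0\Delta$. Assume that $|c|\le2M$ and that $w(\zeta)\le c$ for some $\zeta\in\Delta$. We claim that
\begin{equation}\label{eq_onestep}
\sup_\Delta v\;\le\;\theta_0M
\end{equation}
with $\theta_0<1$ depending only on the data.

\medskip
\noindent{\bf Part (1): No encircling curves}.
Suppose that a closed curve in $\{v>M/2\}\cap(2\Delta_1\setminus\frac12\Delta_1)$ winds around $z$, and hence around $\zeta$. Put $c'=c+M/2$, and let $D'$ be the component of $W\cap\{-w>-c'\}$ containing $\zeta$. It misses the curve, so $D'\subset2\Delta_1$.

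The function $v'=(c'-w)\chi_{D'}$ has supremum $M'\ge M/2$, so $|c'|\le5M'$. Lemma \ref{lemma_DG}, applied to $v'$ in $B'$ with $h=M'/2$, gives $v'\le\frac34M'$ on $\frac12B'\supset D'$. This is absurd.

\medskip
\noindent{\bf Part (2): Measure decay}.
Let $J\ge1$ be an integer, and assume $\e_1\le2^{-(J+1)p}$. For $1\le j\le J$ put
$$
k_j=(1-2^{-j})M,\qquad\psi_j=\frac{(\min\{v,k_{j+1}\}-k_j)_+}{k_{j+1}-k_j},\qquad E_j=\tfrac12B'\cap\{k_j<v<k_{j+1}\}.
$$
Since $(v-k_j)_+\le2^{-j}M$, Lemma \ref{lemma_cacc} gives
$$
\ell(\Delta)^p\dashint_{\frac12B'}g_{\psi_j}^p\,d\mu\;\le\; C\big(1+2^{jp}\Phi(B')\big)\;\le\; C .
$$
By Part (1), Lemma \ref{lemma_loop} applies to $\psi_j$ and $\Delta_1$. As $g_{\psi_j}=0$ a.e.\ in $\frac12B'\setminus E_j$, H\"older's inequality yields
$$
\frac{\mu(B\cap\{v>k_{J+1}\})}{\mu(B)}\;\le\; C\Big(\frac{\mu(E_j)}{\mu(B')}\Big)^{\frac1q-\frac1p}.
$$
The sets $E_j$ are disjoint, so one of them has measure at most $\mu(B')/J$. Fix $J$ so large that the right side is then at most $\e_0$. This also fixes $\e_1$. Lemma \ref{lemma_DG} with $h=2^{-J-1}M$ proves \eqref{eq_onestep} with $\theta_0=1-2^{-J-2}$.

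\medskip
\noindent{\bf Part (3): Iteration}.
Let $w,c,z,r$ be as in Definition \ref{defn_G}. Let $D_j$ be the component of $\Delta(z,2\Lambda_0^jr)\cap\{w>c\}$ containing $z$, and put $M_j=\sup_{D_j}(w-c)$. Then $M_j\ge w(z)-c\ge|c|/2$. Applying \eqref{eq_onestep} to $\Delta(z,2\Lambda_0^{j-1}r)$ gives $M_{j-1}\le\theta_0M_j$. The theorem follows with $\Lambda=2\Lambda_0^j$, where $\theta_0^j<1/8$.
\end{proof}

\section{Counting Tracts}\label{sect_tracts}

In this section and the next, $U\subset\R^2$ is open and $u\in\G(U;\Lambda)$. Constants depend only on $\Lambda$. A disc $\Delta$ is called \emph{interior} if $3\Lambda\Delta\Subset U$.

For $a\ge0$, a \emph{tract at level $a$} is a component $D$ of $U\cap\{|u|>a\}$. The function $u$ has constant sign on $D$. We put
$$
v_D=(|u|-a)\chi_D,\qquad M_D(z,r)=\max_{\ol\Delta(z,r)}v_D ,
$$
and we say that $D$ \emph{reaches} $\Delta(z,r)$ if $M_D(z,r)>0$ and $M_D(z,r)\ge2a$. When the center is fixed, we write $S(r)$ and $M_D(r)$.

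\subsection{Many tracts force growth}

\begin{lemma}\label{lemma_step}
Let a tract $D$ reach an interior disc $\Delta(z_0,t)$. Then there is a point $\zeta\in\partial\Delta(z_0,t)$ with $v_D(\zeta)\ge\frac12M_D(t)$. Moreover, if $\Delta(z_0,t+\Lambda\rho)\Subset U$, then
$$
\text{either}\quad\Delta(\zeta,\rho)\subset D\qquad\text{or}\quad M_D(t+\Lambda\rho)\ge4M_D(t).
$$
\end{lemma}

Taking $a=0$, we see that the boundary of every interior disc $\Delta(z_0,t)$ contains a point where $|u|\ge\frac12S(z_0,t)$.

\begin{proof}
Let $w=\pm u$ be positive on $D$, and let $M=M_D(t)$ be attained at $z$. Suppose that $v_D<M/2$ on the circle, and put $c=a+M/2$. The component $D'$ of $\{w>c\}$ containing $z$ then lies in $D\cap\Delta(z_0,t)$, so $w=c$ somewhere in $\ol\Delta(z,2t)$. Since $M\ge2a$, we have $w(z)-c=M/2\ge c/2$. Definition \ref{defn_G} gives a point of $D'$ where $w-c>4M$, which is impossible. This proves the existence of $\zeta$.

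If $\Delta(\zeta,\rho)\not\subset D$, then $w=a$ somewhere in this disc. Also $w(\zeta)-a\ge M/2\ge a$. Definition \ref{defn_G} with $c=a$ gives a point of $D\cap\Delta(\zeta,\Lambda\rho)$ where $v_D>8v_D(\zeta)\ge4M$.
\end{proof}

\begin{lemma}\label{lemma_few}
Let $\Delta(z_0,R)$ be interior and $r<R$. Suppose that $\nu\ge2$ tracts at the same level reach $\Delta(z_0,r)$, and that $M_D(r)\ge b$ for each of them. Then
$$
S(R)\;\ge\;\frac b2\Big(\frac Rr\Big)^{\nu/(12\Lambda)}.
$$
\end{lemma}

\begin{proof}
Let $t\ge r$ and $\rho=8t/\nu$, with $t+\Lambda\rho\le R$. Apply Lemma \ref{lemma_step} to each tract. The discs $\Delta(\zeta,\rho)$ for which the first alternative holds are disjoint and centered on a circle of radius $t$. So their number is at most $\max\{1,\pi t/\rho\}\le\nu/2$.

For the remaining tracts $M_D$ grows by a factor $4$, and it does not decrease for any tract. Hence the geometric mean of the numbers $M_D(t)$ at least doubles when $t$ is multiplied by $1+8\Lambda/\nu$. Between $r$ and $R$ this can be done at least $\frac{\nu}{8\Lambda}\log\frac Rr-1$ times. Since $(\log2)/8>1/12$, the lemma follows.
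\end{proof}

\subsection{Decay creates tracts}

Wherever $|u|$ doubles over a short distance, tracts of both signs are accessible nearby.

\begin{lemma}\label{lemma_access}
Let $a>0$ and $\Delta(z,\Lambda^2\delta)\Subset U$. Suppose that $|u(z)|\le a/2$ and $S(z,\delta)\ge a$. Then there are polygonal paths $\gamma^+$ and $\gamma^-$ in $\Delta(z,\Lambda^2\delta)$, starting at $z$, such that $\pm u>-a$ on $\gamma^\pm$ and $\pm u>3a$ at the end of $\gamma^\pm$.
\end{lemma}

\begin{proof}
By symmetry assume $u\ge a$ somewhere in $\ol\Delta(z,\delta)$. Definition \ref{defn_G} with $w=-u$, $c=-a$ and $r=\delta$ gives $\gamma^-$, inside $\Delta(z,\Lambda\delta)$. In particular $u\le-a$ somewhere in that disc. Definition \ref{defn_G} with $w=u$, $c=-a$ and $r=\Lambda\delta$ then gives $\gamma^+$.
\end{proof}

The next lemma is the core of the paper. Put $\kappa=640\Lambda^2$.

\begin{lemma}\label{lemma_many}
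Let $\Delta(z_0,3r)\Subset U$, $A>0$, $T\ge1$, and $\rho=\kappa r/T$. Assume the following.
\begin{enumerate}
\item Each circle $|z-z_0|=t$ with $r<t<3r$ contains a point where $|u|\ge A$.
\item We have $|u|\le e^{-T}A$ on $k\ge1$ discs $\Delta(\zeta_i,\rho)$, which lie in the annulus $\{r<|z-z_0|<3r\}$ and whose distances $t_i=|\zeta_i-z_0|$ differ pairwise by at least $2\rho$.
\end{enumerate}
Then, for some $a>e^{-T}A$, at least $k+2$ tracts at level $a$ reach $\Delta(z_0,3r)$.
\end{lemma}

In Part (1) we leave each disc along eight circles, and find one level at which $|u|$ rises steeply on half of them. In Part (2) each of these circles is connected to a positive and to a negative tract. The result is a planar graph with too many edges, unless there are many tracts.

\begin{proof}
{\bf Part (1): A steep level}.
Put $\delta=80r/T$, so that $\Lambda^2\delta=\rho/8$. Let $H_i$ be the closed segment of length $7\rho/4$ with midpoint $\zeta_i$ on the ray from $z_0$ through $\zeta_i$. It meets, in one point each, the eight circles about $z_0$ with radii
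$$
t_i\pm\tfrac18\rho,\quad t_i\pm\tfrac38\rho,\quad t_i\pm\tfrac58\rho,\quad t_i\pm\tfrac78\rho .
$$
This gives $8k$ circles in all. Their open $\rho/8$-neighborhoods are disjoint annuli, contained in $\Delta(z_0,3r)$, and each of these annuli meets only one of the segments.

Let $L=\lfloor T\rfloor\ge T/2$ and $a_l=2^{-l}A$ for $0\le l\le L$. Note that $a_L>e^{-T}A$. Parametrize one of the circles by arc length, starting on $H_i$, and let $\tau_l$ be the first time at which $|u|=a_l$. By the two hypotheses,
$$
0<\tau_L<\dots<\tau_0<6\pi r .
$$
Call $l\in\{0,\dots,L-1\}$ \emph{steep} for this circle if $\tau_l-\tau_{l+1}\le\delta$. At most $6\pi r/\delta\le L/2$ indices are not steep. By averaging, one index $l$ is steep for $n\ge4k$ of the circles. Fix it, put $a=a_l$, and discard the other circles.

On a remaining circle let $\sigma$ be the arc traced up to time $\tau_{l+1}$, and let $z$ be its final point. Then
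$$
|u|\le a/2\ \text{ on }\sigma,\qquad|u(z)|=a/2,\qquad S(z,\delta)\ge a .
$$
Lemma \ref{lemma_access} provides paths $\gamma^\pm\subset\Delta(z,\rho/8)$. Since $|u(z)|>e^{-T}A$, the point $z$ lies outside $\Delta(\zeta_i,\rho)$, so its distance to $H_i$ is at least $\rho/8$. Thus $\gamma^\pm$ miss $H_i$. Moreover $\sigma\cup\gamma^+\cup\gamma^-$ lies in the annulus belonging to this circle.

\medskip
\noindent{\bf Part (2): Euler's formula}.
Let $D_1,\dots,D_\nu$ be the tracts at level $a$ that contain the final point of at least one of the $2n$ paths $\gamma^\pm$. They all reach $\Delta(z_0,3r)$. In each $D_j$ choose a connected finite union of closed segments $P_j$ that contains all these final points in $D_j$.

The sets $P_j$ miss the segments $H_i$ and the arcs $\sigma$, on which $|u|<a$. Stop each path $\gamma^\pm$ at its first meeting with $\bigcup_jP_j$. Since $u>-a$ on $\gamma^+$, this path now ends in a positive tract. Likewise $\gamma^-$ ends in a negative one.

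For each of the $n$ circles, call the set $\sigma\cup\gamma^+\cup\gamma^-$ a \emph{connector}, after removing the initial point of $\sigma$ and the final points of $\gamma^\pm$. The $n$ connectors, the $k$ segments $H_i$ and the $\nu$ sets $P_j$ are connected and pairwise disjoint. Their union is a finite plane graph, as it consists of finitely many segments and circular arcs. Each connector is adjacent to one $H_i$ and to two different sets $P_j$.

Contract each of these $n+k+\nu$ pieces to a vertex, and keep only the three adjacencies of each connector just listed. We obtain a simple bipartite planar graph with $3n$ edges. By Euler's formula,
$$
3n\;\le\;2(n+k+\nu)-4 .
$$
Hence $\nu\ge\frac n2-k+2\ge k+2$.
\end{proof}

\section{Three Circles and Doubling Inequalities}\label{sect_doubling}

Put $T_0=4\Lambda\kappa$, and fix $\lambda=2^m$, with $m$ an integer, so that $\log(\lambda/5)\ge36\Lambda T_0$. Suppose that $\Delta(z,\lambda r)$ is interior and that at least $\max\{2,T/T_0\}$ tracts at level $a>0$ reach $\Delta(z,5r)$. Then Lemma \ref{lemma_few} with $b=2a$ gives
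\begin{equation}\label{eq_grow}
S(z,\lambda r)\;\ge\; a\,e^{3T}.
\end{equation}

\subsection{Propagation of smallness}

\begin{lemma}\label{lemma_decay}
Let $\Delta(z,\lambda r)$ be interior and $T\ge T_0$. Suppose that $S(2r)>0$ and $S(r)\le\frac12e^{-T}S(2r)$. Then, for some $a>\frac12e^{-T}S(2r)$, at least $T/T_0+2$ tracts at level $a$ reach $\Delta(z,5r)$.
\end{lemma}

\begin{proof}
Choose $z_1$ with $|u(z_1)|=S(2r)$ and $|z_1-z|\le2r$. Necessarily $|z_1-z|>r$. By Lemma \ref{lemma_step}, every circle about $z_1$ of radius less than $3r$ contains a point where $|u|\ge A:=\frac12S(2r)$.

Let $\rho=\kappa r/T$. On the ray from $z_1$ through $z$, take the points $\zeta_i$ at distance $(2i-1)\rho$ beyond $z$, for $1\le i\le r/(2\rho)$. There are at least $T/T_0$ of them. The discs $\Delta(\zeta_i,\rho)$ lie in $\Delta(z,r)$, where $|u|\le e^{-T}A$, and in the annulus about $z_1$ with radii $r$ and $3r$. Apply Lemma \ref{lemma_many} with center $z_1$, and note that $\Delta(z_1,3r)\subset\Delta(z,5r)$.
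\end{proof}

\begin{thm}\label{thm_three}
There are $C\ge1$ and $\vartheta\in(0,1)$, depending only on $\Lambda$, such that
$$
S(z_0,2R)\;\le\; C\,S(z_0,R)^\vartheta S(z_0,4R)^{1-\vartheta}
$$
for all $u\in\G(U;\Lambda)$ and all discs $\Delta(z_0,4R)\Subset U$.
\end{thm}

\begin{proof}
Let $\Delta(z,\lambda r)$ be interior. We first show that, with $C_1=2e^{T_0}$,
\begin{equation}\label{eq_three}
S(z,2r)^2\;\le\; C_1\,S(z,r)\,S(z,\lambda r).
\end{equation}
This is clear if $S(2r)\le C_1S(r)$. Otherwise Lemma \ref{lemma_decay} and \eqref{eq_grow} give $S(\lambda r)\ge\frac12e^{2T}S(2r)$ for every $T\ge T_0$ with $2e^TS(r)\le S(2r)$. As $S(\lambda r)$ is finite, this forces $S(r)>0$. The largest admissible $T$ then gives \eqref{eq_three}.

Now put $S_0=S(z_0,4R)$, which we may assume positive, and $r_0=R/(3\Lambda)$. For $y\in\ol\Delta(z_0,2R)$ the disc $\Delta(y,r_0)$ is interior and lies in $\Delta(z_0,4R)$. Fix $\rho\le r_0/\lambda$ and put
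$$
E(y)=\log\big(S_0/S(y,\rho)\big)\in[0,\infty].
$$
If $|y-y'|\le\rho$, then $S(y',\rho)\le S(y,2\rho)$, and \eqref{eq_three} gives $E(y)\le2E(y')+\log C_1$. Iterating along a segment, we get
\begin{equation}\label{eq_chain}
E(y)\;\le\;2^{\lceil4R/\rho\rceil}\big(E(y')+\log C_1\big)\qquad\text{for all }y,y'\in\ol\Delta(z_0,2R).
\end{equation}
Take $\rho=r_0/\lambda$ and $y=z_0$, and let $y'$ be a maximum point of $|u|$ on $\ol\Delta(z_0,2R)$. Then
$$
\log\frac{S_0}{S(z_0,R)}\;\le\; C\Big(\log\frac{S_0}{S(z_0,2R)}+1\Big),
$$
which is the assertion.
\end{proof}

\subsection{The doubling inequality}

Iterating Theorem \ref{thm_three} loses a constant factor at each scale, so it does not exclude zeros of infinite order. We follow individual tracts outward instead. The difficulty is that $|u|$ could be much smaller on these tracts than elsewhere. The next lemma shows that such a gap closes at a geometric rate.

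For a fixed center $z$ and a tract $D$ that reaches $\Delta(z,r)$, put
$$
G_D(r)=\log\frac{S(r)}{M_D(r)}\ge0,\qquad n(r)=\log\frac{S(\lambda r)}{S(r)},\qquad\theta=1-\frac1{2T_0}.
$$

\begin{lemma}\label{lemma_gap}
If $D$ reaches $\Delta(z,r)$ and $\Delta(z,\lambda r)$ is interior, then
$$
G_D(2r)\;\le\;\theta\,G_D(r)+3n(r)+2T_0 .
$$
\end{lemma}

\begin{proof}
Put $T=\frac12G_D(r)$. We always have $G_D(2r)\le G_D(r)+n(r)$, which suffices if $T\le T_0+n(r)$. If $M_D(2r)\ge\frac14e^{-T}S(r)$, then $G_D(2r)\le T+n(r)+\log4$, which also suffices. So assume that
$$
T>T_0+n(r)\qquad\text{and}\qquad M_D(2r)<\tfrac14e^{-T}S(r).
$$
The level of $D$ is at most $\frac12M_D(2r)$. Hence $|u|\le e^{-T}A$ on $D\cap\Delta(z,2r)$, where $A=\frac12S(r)$.

Let $\rho=\kappa r/T$ and $t_j=r+j\Lambda\rho$. Since $r/(\Lambda\rho)=4T/T_0\ge4$, there are at least $2T/T_0$ indices $j\ge1$ with $t_{j+1}\le2r$. For each of them, Lemma \ref{lemma_step} gives a point $\zeta_j$ on the circle of radius $t_j$ such that
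$$
\text{either}\quad\Delta(\zeta_j,\rho)\subset D\qquad\text{or}\quad M_D(t_{j+1})\ge4M_D(t_j).
$$
Suppose that the first alternative occurs at least $T/T_0$ times. Then these discs satisfy hypothesis (2) of Lemma \ref{lemma_many}, and hypothesis (1) holds by Lemma \ref{lemma_step}. Together with \eqref{eq_grow} this gives
$$
S(\lambda r)\ge\tfrac12e^{2T}S(r)\ge e^TS(r),
$$
contradicting $T>n(r)$.

So the second alternative occurs at least $T/T_0$ times, and $M_D(2r)\ge e^{T/T_0}M_D(r)$. Therefore
$$
G_D(2r)\le G_D(r)+n(r)-T/T_0=\theta\,G_D(r)+n(r).\qedhere
$$
\end{proof}

\begin{thm}\label{thm_doubling}
Let $u\in\G(U;\Lambda)$ and $\Delta(z_0,4R)\Subset U$, with $S(z_0,R)>0$. Put
$$
N=\log\frac{S(z_0,4R)}{S(z_0,R)} .
$$
There is $C=C(\Lambda)$ such that the following hold for all $z\in\Delta(z_0,R)$ and $0<r\le R$.
\begin{enumerate}
\item $0<S(z,2r)\le e^{C(N+1)}S(z,r)$.
\item At most $C(N+1)$ components of $\Delta(z_0,4R)\cap\{u\ne0\}$ meet $\Delta(z_0,R)$.
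\item The disc $\Delta(z,r)$ contains a disc of radius $e^{-C(N+1)}r$ on which $u$ has no zero.
\end{enumerate}
\end{thm}

For the first statement we look at a scale where the growth is larger than at all preceding scales. It produces many tracts, which by Lemma \ref{lemma_gap} still carry large values of $|u|$ at scale $R$. There Lemma \ref{lemma_few} limits their number.

\begin{proof}
Replace $U$ by $\Delta(z_0,4R)$, and put $S_0=S(z_0,4R)$ and $r_j=2^{-j}R/(3\Lambda)$. Fix $z\in\Delta(z_0,R)$ as the center. We use \eqref{eq_chain} with $y=z$ and with $y'$ a maximum point of $|u|$ on $\ol\Delta(z_0,R)$. It shows that $S(r_j)>0$ for all $j$, and that
\begin{equation}\label{eq_N1}
N_1:=\log\big(S_0/S(r_J)\big)\;\le\; C(N+1),
\end{equation}
where $J\ge m+2$ is an integer, depending only on $\Lambda$, to be chosen below.

\medskip
\noindent{\bf Part (1): Doubling}.
Put $d_j=\log(S(r_j)/S(r_{j+1}))$. By \eqref{eq_N1}, statement (1) follows once we show that $d_j\le C(N_1+1)$ for all $j$. It suffices to consider indices with
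$$
d:=d_j=\max_{i\le j}d_i .
$$
For $j<J$ we have $d_j\le N_1$. So we may assume $j\ge J$ and $d\ge T_0+1$.

Apply Lemma \ref{lemma_decay} with $r=r_{j+1}$ and $T=d-\log2\ge d/2$. It gives $\nu\ge T/T_0+2$ tracts, at a level $a>S(r_{j+1})$, that reach $\Delta(z,5r_{j+1})\subset\Delta(z,r_{j-2})$. Each of them satisfies
$$
G_D(r_{j-2})\;\le\;\log\frac{S(r_{j-2})}{S(r_{j+1})}\;\le\;3d .
$$
Lemma \ref{lemma_gap} applies at the radii $r_i$ with $m\le i\le j-2$, and there
$$
n(r_i)=d_{i-m}+\dots+d_{i-1}\le md .
$$
Iterating it from $r_{j-2}$ to $r_{J-2}$ gives $G_D(r_{J-2})\le C_2d$, where $C_2=3+2T_0(3m+2)$ does not depend on $J$. For $m\le i\le J$ we have the better bound $n(r_i)\le N_1$. Continuing to $r_m$, we obtain
$$
G_D(r_m)\;\le\;\theta^{J-2-m}C_2\,d+2T_0(3N_1+2T_0).
$$
Choose $J$ so that $\theta^{J-2-m}C_2\le\frac12$.

Now apply Lemma \ref{lemma_few} with the radii $r_m$ and $r_0=\lambda r_m$, and with $b=\min_DM_D(r_m)$. By the choice of $\lambda$,
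$$
d\;\le\;3T\;\le\;\frac{\nu\log\lambda}{12\Lambda}\;\le\;\log\frac{2S(r_0)}{b}\;\le\;\log2+N_1+\max_DG_D(r_m)\;\le\;\frac d2+C(N_1+1).
$$
Hence $d\le C(N_1+1)$.

\medskip
\noindent{\bf Part (2): Nodal domains}.
Let $D$ be a tract at level $0$ that contains $z$. Then $G_D(r_j)=0$ for large $j$. By Part (1), $n(r_i)\le C(N+1)$ for all $i\ge m$. So Lemma \ref{lemma_gap} gives $G_D(r_m)\le C(N+1)$, and with \eqref{eq_N1},
$$
M_D(z,r_m)\;\ge\; b:=e^{-C(N+1)}S_0 .
$$
Cover $\Delta(z_0,R)$ by a bounded number of discs $\Delta(y,r_m)$ with $y\in\Delta(z_0,R)$. Every tract at level $0$ that meets $\Delta(z_0,R)$ satisfies $M_D(y,2r_m)\ge b$ for one of these points $y$. For each $y$, Lemma \ref{lemma_few} with the radii $2r_m$ and $r_0$ bounds the number of such tracts by $C(N+1)$.

\medskip
\noindent{\bf Part (3): Porosity}.
Let $y_0$ be a maximum point of $|u|$ on $\ol\Delta(z,r/2)$, and let $\zeta$ be any zero of $u$. Put $t=|y_0-\zeta|$, and suppose that $(2\Lambda)^kt\le r/4$ for some integer $k\geq0$. Definition \ref{defn_G} with $c=0$ gives, one after another, points $y_1,\dots,y_k$ with
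$$
|y_i-\zeta|\le(2\Lambda)^it\qquad\text{and}\qquad|u(y_i)|\ge8^i|u(y_0)| .
$$
They lie in $\ol\Delta(z,r)$, so (1) gives $8^k\le e^{C(N+1)}$. It follows that $t\ge e^{-C(N+1)}r$ with a larger constant $C$. Thus a disc of this radius about $y_0$ contains no zero, and it lies in $\Delta(z,r)$ if $C\ge\log2$.
\end{proof}

\section{Unique Continuation for Quasi-Minimizers}\label{sect_uc}

We can now combine the two halves of the argument.

\begin{thm}\label{thm_main}
Assume Standing Hypotheses \ref{standhyp}, and let $\Omega\subset X$ be a connected open set that is covered by planar charts. Let $u\not\equiv0$ be a quasi-minimizer with potential $f$ in $\Omega$, and let $E\subset\Omega$ be compact. Then the following hold.
\begin{enumerate}
\item There are $C,\rho_0>0$ such that
$$
0\;<\;\sup_{B(x,2r)}|u|\;\le\; C\sup_{B(x,r)}|u|\qquad\text{for all }x\in E,\ 0<r\le\rho_0 .
$$
In particular $\sup_{B(x,r)}|u|\ge cr^\beta$ for some $c,\beta>0$, so $u$ has no zero of infinite order.
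\item $\mu(\{u=0\})=0$.
\item Only finitely many nodal domains of $u$ meet $E$.
\end{enumerate}
If $f=0$ and $u$ is not constant, the same holds for $u-c$ with any $c\in\R$. In that case the estimates of Theorems \ref{thm_three} and \ref{thm_doubling} hold for $u-c$ throughout each chart contained in $\Omega$, with constants depending only on the data.
\end{thm}

\begin{proof}
By Theorem \ref{thm_growth}, every point of $\Omega$ has a chart neighborhood $U'$ with $u\in\G(U';\Lambda)$. The set of points near which $u$ vanishes identically is open, and by Theorem \ref{thm_three} it is relatively closed in $\Omega$. Hence it is empty. So Theorem \ref{thm_doubling} applies to all small discs about each point, and $E$ is covered by finitely many of the discs $\Delta(z_0,R)$ in that theorem. This proves (3).

Let $x$ lie in one of these discs and let $r$ be small. By Lemma \ref{lemma_chart}(2) there is a disc $\Delta$ about $x$ with $r/C\le\ell(\Delta)\le r$. By Lemma \ref{lemma_chart}(1), $\Delta\subset B(x,r)$, and $B(x,2r)$ lies in a bounded dilate of $\Delta$. So (1) follows from boundedly many applications of Theorem \ref{thm_doubling}(1).

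By Theorem \ref{thm_doubling}(3) and Lemma \ref{lemma_chart}, the function $u$ is nonzero on a fixed proportion of the measure of $B(x,r)$. Thus $\{u=0\}$ has no density points, and (2) follows from the Lebesgue differentiation theorem.

If $f=0$, then $u-c$ is again a quasi-minimizer, and Theorem \ref{thm_growth} holds in the whole chart.
\end{proof}

\begin{cor}\label{cor_eq}
Let $U\subset\R^2$ be a domain. Let $u\not\equiv0$ be either a continuous weak solution in $U$ of an equation with the structure \eqref{eq_struct}, or an $\infty$-harmonic function in $U$. Then $u$ has no zero of infinite order, its zero set has measure zero, and its nodal domains form a locally finite family.
\end{cor}

\begin{proof}
In the first case use Example \ref{eg_qmin}(2) and Theorem \ref{thm_main}. In the second case $u\in\G(U;10)$ by Example \ref{eg_infty}, and the proof of Theorem \ref{thm_main} applies unchanged.
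\end{proof}

Dr\'abek and Robinson \cite{DR} showed that a Dirichlet eigenfunction of the $p$-Laplacian belonging to their $n$th variational eigenvalue, $n\ge2$, has at most $2n-2$ nodal domains. They obtained the bound $n$ under the hypothesis that the zero set of every eigenfunction has empty interior. Eigenfunctions are continuous and solve an equation with the structure \eqref{eq_struct}, so Corollary \ref{cor_eq} verifies this hypothesis in the plane.

\begin{cor}\label{cor_eigen}
Let $U\subset\R^2$ be a bounded smooth domain and $1<p<\infty$. The zero set of every Dirichlet eigenfunction of the $p$-Laplacian in $U$ has measure zero. An eigenfunction belonging to the $n$th variational eigenvalue, as defined in \cite{DR}, has at most $n$ nodal domains.
\end{cor}

\begin{rmk}\label{rmk_sharp}
(1) The assumption on charts cannot be dropped, even for Ahlfors $2$-regular spaces. Glue three half-planes $\{x_1\ge0\}$ along their boundary lines. The resulting space satisfies Standing Hypotheses \ref{standhyp} for every $p$. The function equal to $x_1$, $-x_1$ and $0$ on the three half-planes is a minimizer, because the three fluxes balance.

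(2) The source term $f_0$ of \cite{GMP} cannot be allowed. The function $(x_1)_+^2$ solves a Poisson equation with bounded right side.

(3) The functions $\operatorname{Re}z^n$ show that the dependence on $N$ in Theorem \ref{thm_doubling}(1) and (2) is of the right order.

(4) We used the Caccioppoli inequality on each component of a level set separately. This is more than membership in a De Giorgi class as defined in \cite{KS,GMP}, and we do not know whether that weaker assumption suffices. Our results also say nothing about the difference of two solutions of a nonlinear equation.
\end{rmk}

\begin{thebibliography}{GMP}

\bibitem[Al]{Al} G. Alessandrini, \emph{Strong unique continuation for general elliptic equations in 2D}, J. Math. Anal. Appl. 386 (2012).

\bibitem[AM]{AM} G. Alessandrini and R. Magnanini, \emph{Elliptic equations in divergence form, geometric critical points of solutions, and Stekloff eigenfunctions}, SIAM J. Math. Anal. 25 (1994).

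\bibitem[AS]{AS} G. Alessandrini and M. Sigalotti, \emph{Geometric properties of solutions to the anisotropic $p$-Laplace equation in dimension two}, Ann. Acad. Sci. Fenn. Math. 26 (2001).

\bibitem[BB]{BB} A. Bj\"orn and J. Bj\"orn, \emph{Nonlinear Potential Theory on Metric Spaces}, EMS Tracts in Mathematics 17, European Mathematical Society, 2011.

\bibitem[BI]{BI} B. Bojarski and T. Iwaniec, \emph{$p$-harmonic equation and quasiregular mappings}, Banach Center Publ. 19 (1987).

\bibitem[BK]{BK} M. Bonk and B. Kleiner, \emph{Quasisymmetric parametrizations of two-dimensional metric spheres}, Invent. Math. 150 (2002).

\bibitem[BCG]{BCG} A. Bou-Rabee, W. Cooperman and S. Ganguly, \emph{Unique continuation on planar graphs}, arXiv preprint, 2023.

\bibitem[CEG]{CEG} M. G. Crandall, L. C. Evans and R. F. Gariepy, \emph{Optimal Lipschitz extensions and the infinity Laplacian}, Calc. Var. Partial Differential Equations 13 (2001).

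\bibitem[DR]{DR} P. Dr\'abek and S. B. Robinson, \emph{On the generalization of the Courant nodal domain theorem}, J. Differential Equations 181 (2002).

\bibitem[GG]{GG} M. Giaquinta and E. Giusti, \emph{Quasi-minima}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).

\bibitem[Gi]{Gi} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem[GMP]{GMP} J. Gong, J. J. Manfredi and M. Parviainen, \emph{Nonhomogeneous variational problems and quasi-minimizers on metric spaces}, arXiv:1008.4976.

\bibitem[GM]{GM} S. Granlund and N. Marola, \emph{Vanishing properties of sign changing solutions to $p$-Laplace type equations in the plane}, Complex Var. Elliptic Equ. (2014).

\bibitem[GK]{GK} C.-Y. Guo and M. Kar, \emph{Quantitative uniqueness estimates for $p$-Laplace type equations in the plane}, Nonlinear Anal. 143 (2016).

\bibitem[KZ]{KZ} S. Keith and X. Zhong, \emph{The Poincar\'e inequality is an open ended condition}, Ann. of Math. 167 (2008).

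\bibitem[KS]{KS} J. Kinnunen and N. Shanmugalingam, \emph{Regularity of quasi-minimizers on metric spaces}, Manuscripta Math. 105 (2001).

\bibitem[La]{La} E. M. Landis, \emph{Some problems of the qualitative theory of second order elliptic equations (case of several independent variables)}, Russian Math. Surveys 18 (1963).

\bibitem[Man]{Man} J. J. Manfredi, \emph{$p$-harmonic functions in the plane}, Proc. Amer. Math. Soc. 103 (1988).

\bibitem[Ma]{Ma} O. Martio, \emph{Counterexamples for unique continuation}, Manuscripta Math. 60 (1988).

\bibitem[Mi]{Mi} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. 54 (1974).

\bibitem[Na]{Na} N. Nadirashvili, \emph{Metric properties of eigenfunctions of the Laplace operator on manifolds}, Ann. Inst. Fourier 41 (1991).

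\bibitem[NPS]{NPS} F. Nazarov, L. Polterovich and M. Sodin, \emph{Sign and area in nodal geometry of Laplace eigenfunctions}, Amer. J. Math. 127 (2005).

\bibitem[Se]{Se} S. Semmes, \emph{Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities}, Selecta Math. 2 (1996).

\end{thebibliography}
\end{document}
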